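\documentclass[10pt,openany]{book}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}

\title{Optimality of Romik's Ambidextrous Sofa}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frontmatter
\maketitle

\chapter*{Abstract}
We solve the \emph{ambidextrous moving sofa problem}: a connected shape that can take both left and right turns in a hallway of unit width has area at most $1.644955\cdots$, and Romik's sofa is the only one of that area.

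\tableofcontents
\mainmatter

\chapter{Ambidextrous Moving Sofa Problem}

\section{Introduction}

Gerver's sofa has a hollow on one side, so it can turn only towards that side. Soon after Moser posed the moving sofa problem in 1966 \cite{Mos}, Conway and others took up the two-sided question (see \cite{CFG,Rom}):
\begin{quote}
How large can the area of a connected planar shape be, if it must take right-angled turns both to the left and to the right in a hallway of unit width?
\end{quote}

\begin{definition}
The \emph{hallway} $L$ is the union of the \emph{arms} $(-\infty,1]\times[0,1]$ and $[0,1]\times(-\infty,1]$. Let $L'$ be its reflection in the line $y=1/2$. The two hallways have the same horizontal arm.
\end{definition}

\begin{definition}
An \emph{ambidextrous sofa} is a compact connected set $S\subset\R^2$ with the following property. From one and the same position in the horizontal arm, $S$ can be carried by a continuous rigid motion inside $L$ into the vertical arm of $L$, and by another inside $L'$ into the vertical arm of $L'$. We write $|S|$ for its area.
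\end{definition}

Maruyama \cite{Mar} and Gibbs \cite{Gib} studied the problem numerically. Romik \cite{Rom} turned the balance condition of Gerver \cite{Ger} into differential equations, solved them, and proposed the resulting shape $\Sigma$ as the answer. Its area is
\[
\alpha:=\beta+\cot\beta-2=1.644955\cdots,\qquad\text{where}\quad 4\tan^3\beta+3\tan\beta=1,\quad 0<\beta<\pi/4 .
\]
Kallus and Romik \cite[Section 5]{KR} noted that their bound $2.37$ for one corner applies here too, and asked for better ones. Baek's solution of the one-corner problem \cite{Bae} lowers this to $2.2195\cdots$. The best bounds on the maximum area that we know of are thus
\[
1.6449\cdots\le\alpha_{\max}\le 2.2195\cdots .
\]
For recent work on other variants, see \cite{He,Tan}. We close this gap and determine the maximizer.

\begin{theorem}\label{thm:main}
Every ambidextrous sofa $S$ has area $|S|\le\alpha$. Equality holds if and only if $S$ is congruent to Romik's sofa $\Sigma$.
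\end{theorem}

Nothing is assumed about the symmetry of $S$, the regularity of its boundary, or the angle through which it rotates. The theorem also holds for shapes that pass through a zigzag corridor (Corollary \ref{cor:zigzag}). The proof is self-contained, and its numerical inequalities can be checked on a calculator. It has three steps.

\begin{enumerate}
\item Split the area into two copies of a functional $\F$ that involves only one of the two turns (Section \ref{ov:split}, Chapter \ref{ch:profiles}).
\item Prove the sharp inequality $\F\le\alpha/2$, with a remainder term (Section \ref{ov:niche}).
\begin{enumerate}
\item Bound the area swept out by the inner walls from below (Chapter \ref{ch:niche}).
\item Show that the linear terms cancel and the rest has a sign (Chapter \ref{ch:ineq}).
\end{enumerate}
\item Use the remainder term to show that a sofa of area at least $\alpha$ rotates through the full right angle (Section \ref{ov:angle}, Chapter \ref{ch:main}).
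\end{enumerate}

Several ideas come from earlier work. From Baek \cite{Bae0,Bae} we take the plan of bounding the area by a quadratic expression in support functions that is exact at the candidate, the division of the niche into a core and tails, and the use of Mamikon's tangent sweeps. The identities that cancel our linear terms are Romik's balance equations. The use of the hallway at angle $\pi/4$ for a first estimate goes back to Hammersley \cite{Ham}, and the first estimate of the rotation angle to Gerver \cite{Ger}.

\section{Splitting the Area}\label{ov:split}
\begin{quote}
\textbf{Summary:} Two vertical cuts separate the constraints of the two turns.
\end{quote}

Fix the sofa in the strip $0\le y\le1$ and let the hallway move. In one turn, the outer walls bound the sofa from above and the inner walls cut a \emph{niche} from below. In the other turn the roles are reversed. The niche of one turn may overlap the region removed by the outer walls of the other, so the two losses cannot simply be added.

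We cut the sofa at a fixed distance $\delta$ from each of its ends. In the two end pieces we use only outer walls, and in the middle piece only inner walls. Each turn then accounts for the top of the ends and the bottom of the middle, or the reverse. This defines $\F$. For $\Sigma$ the cuts pass through its highest and lowest points, and nothing is lost.

\section{Bounding the Niche}\label{ov:niche}
\begin{quote}
\textbf{Summary:} We bound the niche directly, with no injectivity condition and no passage to a maximizer.
\end{quote}

Start from the triangle cut out at angle $\pi/4$. On its right, the angles above $\pi/4$ add a \emph{tail}, and the angles below $\pi/4$ add a \emph{core}. To bound the tail we assign one wall to each vertical line.

The core is harder, because a wall may sweep over a point many times. We replace the wall by a concave envelope, which sweeps over each point once. Some of the points so counted are not in the niche. However, the envelope differs from the wall only where the outer wall removes extra area from the end piece. This pays for the wrongly counted points, up to a small quadratic error.

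\section{Rotation Angle}\label{ov:angle}
\begin{quote}
\textbf{Summary:} Omitting an angle $\epsilon$ of the rotation gains $O(\epsilon^3)$ and loses at least a multiple of $\epsilon^2$.
\end{quote}

A sofa that rotates by only $\pi/2-\epsilon$ lies in a long rhombus. Rounding the two obtuse corners of the rhombus restores all missing hallways and removes an area of about $\epsilon^3/48$. On the other hand, the rhombus keeps the ends of the sofa from reaching both sides of the strip, and the remainder term detects this.

\chapter{Romik's Sofa}\label{ch:romik}

Section \ref{sec:walls} fixes notation for moving walls. Section \ref{sec:data} describes $\Sigma$ and lists the identities we need. Section \ref{sec:area} checks that $\Sigma$ is an ambidextrous sofa of area at least $\alpha$. The shape and its area are due to Romik \cite{Rom}.

\section{Moving Walls}\label{sec:walls}

Let $u_t:=(\cos t,\sin t)$ and $v_t:=(-\sin t,\cos t)$. Let $R_t$ be the rotation by $t$, and $H:=\R\times[0,1]$. Write $x_\pm:=\max(\pm x,0)$. Put
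\[
\gamma:=\pi/2-\beta,\qquad I:=[\beta,\pi/4],\qquad J:=[\pi/4,\pi/2].
\]
We often use the variable $m:=\cot t$. A prime denotes $d/dt$, a dot denotes $d/dm$, and $dm$ is the positive measure $dt/\sin^2t$. It gives $J$ mass one, and $\|\cdot\|$ is the norm of $L^2(J,dm)$. An integral without limits is over $0<t<\pi/2$.

\begin{definition}\label{def:walls}
For Lipschitz functions $a,c$ of $t$, define the \emph{inner corner} $\bx(t):=a(t)u_t+c(t)v_t$ and
\[
p:=c-a',\qquad q:=c'+a .
\]
For a fixed point $\bz$, put $\xi(t):=a(t)-\bz\cdot u_t$ and $\eta(t):=c(t)-\bz\cdot v_t$. The \emph{inner quadrant} $Q(t)$ is the set of $\bz$ with $\xi(t)>0$ and $\eta(t)>0$.
\end{definition}

\begin{lemma}\label{lem:sweep}
Suppose that $a$ and $c$ are differentiable at $t$.
\begin{enumerate}
\item At $\bz=\bx(t)-\rho v_t$ we have $\xi'(t)=\rho-p(t)$, and the map $(t,\rho)\mapsto\bz$ has Jacobian $|p-\rho|$.
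\item At $\bz=\bx(t)-\rho u_t$ we have $\eta'(t)=q(t)-\rho$, and the map $(t,\rho)\mapsto\bz$ has Jacobian $|q-\rho|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiate, using $u_t'=v_t$, $v_t'=-u_t$ and $\bx'=-pu_t+qv_t$.
\end{proof}

By the area formula for Lipschitz maps, the integral of the Jacobian over a Borel set is at least the area of its image, with equality if the map is injective on that set.

\section{Definition of Romik's Sofa}\label{sec:data}

\begin{definition}
Let $\delta:=1/(6\sin\beta)$, $\ell^*:=2\delta$ and $C:=1/\sin(\beta/2+\pi/8)$. Put
\[
f(t):=C\sin(t/2+\pi/8),\qquad g(t):=C\cos(t/2+\pi/8)=f(\pi/2-t),
\]
\[
\bA(t):=\begin{cases}(\ell^*,\tfrac12)&0\le t<\beta,\\
(0,\tfrac12)+\tfrac23g\,u_t-\tfrac13f\,v_t&\beta\le t\le\gamma,\\
(\delta,\tfrac12)+\tfrac12u_t&\gamma<t\le\pi/2,\end{cases}
\qquad
r(t):=\begin{cases}0&0\le t<\beta,\\ g/2&\beta\le t\le\gamma,\\ 1/2&\gamma<t\le\pi/2.\end{cases}
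\]
\end{definition}

By the double angle formula, the equation for $\beta$ says that $\tan(\beta/2+\pi/8)=2\tan\beta$. So $f(\beta)=g(\gamma)=1$ and $g(\beta)=f(\gamma)=\frac12\cot\beta$. These values make $\bA$ continuous. From $f'=g/2$ and $g'=-f/2$ we get
\begin{equation}\label{eq:r}
\bA'=r\,v_t,\qquad \int r\cos t\,dt=\tfrac12,\qquad\int r\sin t\,dt=\delta,\qquad\int r\,dt=\alpha/2 .
\end{equation}
Also $0\le r<0.84$, and on $J$ the function $r$ is nonincreasing and at least $1/2$.

\begin{definition}
Let $a^*(t):=\bA(t)\cdot u_t-1$ and $c^*(t):=a^*(\pi/2-t)$. They determine $\bx^*,p^*,q^*,Q^*$ by Definition \ref{def:walls}. \emph{Romik's sofa} $\Sigma$ is the intersection of
\[
H\cap\bigcap_{0\le t\le\pi/2}\big(\bx^*(t)+R_tL\big)
\]
with its reflection in the line $y=1/2$.
\end{definition}

The curve $\bx^*$ is the rotation path of \cite{Rom}, translated horizontally. We have $q^*(t)=p^*(\pi/2-t)$. Since $(a^*)'=\bA\cdot v_t$, we find $p^*=3\delta\sin t-\frac12\le0$ on $[0,\beta]$, and $p^*=f-1\ge0$ on $I$. This gives the balance equations
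\begin{equation}\label{eq:balance}
p^*(\beta)=0,\qquad (p^*)'=r\ \text{ on }I,\qquad q^*_+=2r-1\ \text{ on }J .
\end{equation}

\begin{definition}
Let $\bB=(x_B,y_B):=\bA-u_t=\bx^*-p^*v_t$, and let $\sigma:=\delta-x_B$ on $J$. Write $\bx^*(\pi/4)=(0,Y^*)$. Define $s^*$ and $\varrho^*$ by
\[
a^*=\ell^*\cos t+(1-s^*)\sin t-1,\qquad\varrho^*:=\dot s^* .
\]
Finally, put
\[
\hat\sigma:=\sigma(\pi/4),\qquad M_1:=\int_J\sigma\,dm,\qquad M_2:=\int_J\sigma^2dm,\qquad T:=\frac12\int_Jy_B^2\sec^2t\,dt .
\]
\end{definition}

We have $\bB'=-(1-r)v_t$ and $\bB(\pi/2)=(\delta,0)$. Moreover, $x_B$ is the $m$-derivative of $a^*/\sin t$, and $y_B\sec^2t$ is the $t$-derivative of $a^*/\cos t$. The function $\varrho^*=\ell^*-\bA\cdot u_0$ increases from $0$ to $\delta$, with $(\varrho^*)'=r\sin t$. The constants are
\begin{gather*}
\beta=0.28965\cdots,\qquad\sin\beta=0.28562\cdots,\qquad C=1.95307\cdots,\qquad\delta=0.58352\cdots,\\
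Y^*=\tfrac12+\tfrac23C-\sqrt2=0.38783\cdots,\qquad s^*(\pi/4)=\ell^*-Y^*-\sqrt2+1=0.36499\cdots,\\
\hat\sigma=\delta-\tfrac12(C-\sqrt2)=0.31409\cdots,\qquad M_1=\delta-Y^*=0.19568\cdots .
\end{gather*}

\begin{lemma}\label{lem:data}
The following hold.
\begin{enumerate}
\item $y_B(\pi/4)+p^*(\pi/4)/\sqrt2=Y^*$ and $Y^*+2\int_Ip^*\sin t\,dt=\frac12$.
\item $T=\int_Jy_Bx_B'\,dt-\frac12y_B(\pi/4)^2$.
\item $\sigma$ is decreasing, $0\le\sigma\le\frac12\cos t$, $\sigma(\gamma)>0.142$, and $M_2\le0.048$.
\item On $I$ we have $\cos t\ge1.007-0.601\sin^2t$ and $f\le0.658+1.2\sin t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first identity of (1) comes from $\bB=\bx^*-p^*v_t$. For the second, integration by parts gives
\[
\int_Ip^*\sin t\,dt=-p^*(\pi/4)/\sqrt2+\int_Ir\cos t\,dt=-\tfrac12(C-\sqrt2)+\tfrac16C .
\]
For (2), use $x_B'=-y_B'\tan t$ and integrate by parts.

For (3), write $\sigma(t)=\int_t^{\pi/2}(1-r(\tau))\sin\tau\,d\tau$. This gives the first three claims, with $\sigma(\gamma)=\frac12\sin\beta$. It also shows that $\sigma/\cos t$ is nondecreasing. Let $\sigma_\circ:=M_1\cos t/(\sqrt2-1)$. Then $\sigma-\sigma_\circ$ has $dm$-mean zero on $J$ and passes from nonpositive to nonnegative values, while $\sigma+\sigma_\circ$ decreases. Hence
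\[
M_2\le\|\sigma_\circ\|^2=M_1^2(1-\pi/4)/(\sqrt2-1)^2<0.048 .
\]

In (4), $\cos t$ is a concave function of $\sin^2t$, so it is enough to check the two endpoints. The bound on $f$ follows from $f(\beta)=1$ and $f'<0.84<1.2\cos t$.
\end{proof}

\section{Area of Romik's Sofa}\label{sec:area}

\begin{lemma}\label{lem:value}
We have $\displaystyle\ \ell^*-\int(\varrho^*)^2dm-(Y^*)^2-2T-\int_I(p^*)^2dt=\alpha/2$.
\end{lemma}

\begin{proof}
Integrate by parts, using \eqref{eq:r} and \eqref{eq:balance}:
\begin{align*}
\int(\varrho^*)^2dm&=\int r\,s^*\sin t\,dt=\ell^*-\int r(a^*+1)\,dt,\\
2T&=\int_Jy_B\,(a^*/\cos t)'\,dt=-Y^*y_B(\pi/4)+\int_J(1-r)a^*\,dt,\\
\int_I(p^*)^2dt&=\int_Ip^*\big(c^*-(a^*)'\big)\,dt=\int_J(2r-1)a^*\,dt+\int_Ira^*\,dt-Y^*p^*(\pi/4)/\sqrt2 .
\end{align*}
By Lemma \ref{lem:data}(1), these add up to $\ell^*-(Y^*)^2-\int r\,dt$.
\end{proof}

\begin{definition}
Let $K$ be the convex hull of the curve $\bA$ and its images under the reflections in $x=0$ and $y=1/2$ and their composition. Let $N:=H\cap\bigcup_{0<t<\pi/2}Q^*(t)$, and let $N'$ be its reflection in $y=1/2$. Thus $\Sigma=K\setminus(N\cup N')$.
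\end{definition}

\begin{proposition}\label{pro:romik}
The set $\Sigma$ is an ambidextrous sofa. It is the closure of its interior, and $|\Sigma|\ge\alpha$.
\end{proposition}

\begin{proof}
The height of $\bx^*(t)$ is symmetric about $t=\pi/4$. It equals $\frac12+p^*\cos t-\sin t$ on $[0,\beta]$, and $\frac12+\frac23C\cos\frac{3\tau}2-\sqrt2\cos\tau$ at $t=\pi/4-\tau\in I$. So it is less than $1/2$, and it vanishes at $t=0$ and $t=\pi/2$. The boundaries of the $Q^*(t)$ are uniformly Lipschitz graphs when $t$ stays away from these two angles. Hence $N=\{0\le y<n^*(x)\}$ for a continuous function $n^*<1/2$.

It follows that $\Sigma=\{|x|\le\ell^*,\ |y-\frac12|\le h(x)\}$ for a continuous $h$ that is positive on $(-\ell^*,\ell^*)$. So $\Sigma$ is connected and is the closure of its interior. The hallways $\bx^*(t)+R_tL$ move continuously, and they contain $\Sigma$ in one arm at $t=0$ and in the other at $t=\pi/2$. They and their reflections give the two motions.

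Each of the four components of $([-\ell^*,\ell^*]\times[0,1])\setminus K$ has area $\int\varrho^*r\cos t\,dt=\frac12\int(\varrho^*)^2dm$. The triangle $H\cap Q^*(\pi/4)$ has area $(Y^*)^2$.

Now take $\bz\in H$ outside the closure of this triangle and off the curve $\bx^*$, and suppose that $\bz\in Q^*(t)$ for some $t>\pi/4$. Apply Lemma \ref{lem:sweep} at the first $t>\pi/4$ with $\bz\in\partial Q^*(t)$. Either $\bz=\bB-\rho v_t$ with $0\le\rho\le y_B\sec t$, or $\bz=\bx^*-\rho u_t$ with $0\le\rho\le q^*$. Such points have area at most $T+\frac12\int_I(p^*)^2dt$. The angles $t<\pi/4$ are symmetric. So $|\Sigma|\ge|K|-2|N|\ge\alpha$ by Lemma \ref{lem:value}.
\end{proof}

\chapter{Profiles}\label{ch:profiles}

This chapter sets up the problem for one turn, as outlined in Section \ref{ov:split}. Section \ref{sec:statement} states the main inequality. Section \ref{sec:first} proves it for profiles that already fail a test at the angle $\pi/4$.

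\section{Statement}\label{sec:statement}

In the following definition, $k$ and $n$ stand for the top and the bottom of a sofa. We do not require $n\le k$.

\begin{definition}
Let $\delta<\ell\le\sqrt2$. A \emph{profile} is a pair of Borel functions $k,n:[-\ell,\ell]\to[0,1]$ such that the inequalities
\begin{equation}\label{eq:forbidden}
(\bz_1-\bz)\cdot u_t>1,\qquad(\bz_2-\bz)\cdot v_t>1
\end{equation}
never hold together for $0<t<\pi/2$, points $\bz_1,\bz_2$ on the graph of $k$, and $\bz$ on the graph of $n$. Its \emph{value} is
\[
\F:=\int_{\ell-\delta\le|x|\le\ell}\big(k-\tfrac12\big)\,dx+\int_{|x|\le\ell-\delta}\big(\tfrac12-n\big)\,dx .
\]
The \emph{mirror} profile is $(k(-x),n(-x))$. It has the same value. A bar marks a quantity computed from the mirror profile.
\end{definition}

\begin{definition}
The \emph{depth function} of a profile is
\[
s(t):=\inf_{\ell-\delta\le x\le\ell}\big(1-k(x)+(\ell-x)\cot t\big),\qquad0<t\le\pi/2 .
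\]
Put $\varrho:=\dot s$, $s_0:=s(\pi/2)$ and $s_1:=s(\pi/4)$. The subscript is the value of $m$.
\end{definition}

So the supporting line of the right end piece with normal $u_t$ passes through $(\ell,1-s(t))$, and $s_0$ is the distance from that piece to the line $y=1$.

\begin{theorem}[Profile inequality]\label{thm:profile}
Let $\phi(d):=\min(d^2/12,\,1/100)$. Every profile satisfies
\[
\F\le\alpha/2-\phi(s_0)-\phi(\bar s_0).
\]
If $\F=\alpha/2$, then $\ell=\ell^*$ and $s=\bar s=s^*$.
\end{theorem}

The proof ends in Section \ref{sec:sum}. Until then we fix a profile.

\section{First Estimates}\label{sec:first}

As a function of $m$, $s$ is concave, with $0\le s\le1$ and $0\le\varrho\le\delta$. In particular,
\begin{equation}\label{eq:concave}
s_1\cot t\le s(t)\le s_1\ \text{ on }J,\qquad s(t)\ge s_1\ \text{ on }I .
\end{equation}

\begin{definition}
The \emph{inner walls} of the profile are given by
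\[
a(t):=\ell\cos t+(1-s(t))\sin t-1,\qquad c(t):=\bar a(\pi/2-t).
\]
They determine $\bx,p,q,Q$ by Definition \ref{def:walls}. The line $\bz\cdot u_t=a(t)$ is the graph of
\[
b_t(x):=a(t)/\sin t-x\cot t .
\]
Write $\bx(\pi/4)=(Z,Y)$ and $\kappa:=\ell-(s_1+\bar s_1)/2$. Then
\[
Z=(\bar s_1-s_1)/2,\qquad Y=\kappa+1-\sqrt2,\qquad \ell-Z=\kappa+s_1 .
\]
\end{definition}

The functions $a$ and $c$ are Lipschitz, and are differentiable outside a countable set. Note that $\bar Y=Y$ and $\bar Z=-Z$.

\begin{lemma}\label{lem:under}
Let $0<t<\pi/2$ and $|x|\le\ell$. If $(x,y)\in Q(t)$, then $y<n(x)$. In particular, $n(x)\ge b_t(x)$ whenever $x\ge\bx(t)\cdot u_0$.
\end{lemma}

\begin{proof}
The numbers $a(t)+1$ and $c(t)+1$ are suprema of $\bz\cdot u_t$ and $\bz\cdot v_t$ over parts of the graph of $k$. So $(x,n(x))\notin Q(t)$. A point of $Q(t)$ stays in $Q(t)$ when it moves down, and the first claim follows. To the right of $\bx(t)$, the boundary of $Q(t)$ is the graph of $b_t$.
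\end{proof}

\begin{lemma}\label{lem:end}
We have $\displaystyle\int_{\ell-\delta}^\ell(1-k)\,dx\ge\delta s_0+\frac12\int\varrho^2dm$.
\end{lemma}

\begin{proof}
Let $0\le\rho\le\delta$. Since $\varrho$ is nonincreasing in $m$,
\[
1-k(\ell-\rho)\ge\sup_t\,(s(t)-\rho\cot t)=s_0+\int(\varrho-\rho)_+\,dm .
\]
Integrate over $\rho$.
\end{proof}

\begin{lemma}\label{lem:first}
We have
\[
\F+\frac{s_0+\bar s_0}{12}\le\min\Big(\sqrt2-\frac34+Y-Y_+^2,\ \ \frac{\sqrt2}2-\frac9{32}+\frac{2\ell-s_1}4\Big).
\]
\end{lemma}

\begin{proof}
The value $\F$ is $\ell=\sqrt2-1+Y+(s_1+\bar s_1)/2$, minus the integrals of $1-k$ over the two ends, minus the integral of $n$ over the middle. Let $j:=(\frac12-s_1)_+$. We have $\|\varrho\|\ge s_1-s_0$ and $\delta-\frac12>\frac1{12}$. So Lemma \ref{lem:end} gives
\[
\frac{s_1}2-\int_{\ell-\delta}^\ell(1-k)\,dx\le\frac18-\frac12\Big(s_1-s_0-\frac12\Big)^2-\Big(\delta-\frac12\Big)s_0\le\frac18-\frac{j^2}2-\frac{s_0}{12}.
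\]
The part of $Q(\pi/4)$ above $y=0$ has area $Y_+^2$. The zero of $b_{\pi/4}$ is at $\ell-s_1+1-\sqrt2\le\ell-\delta+j-0.33$. So at most $\frac12(j-0.33)_+^2$ of this area lies in $x>\ell-\delta$, and similarly on the left. By Lemma \ref{lem:under},
\[
\F+\frac{s_0+\bar s_0}{12}\le\sqrt2-\frac34+Y-Y_+^2-\Phi(j)-\Phi(\bar j),\qquad\Phi(j):=\tfrac12j^2-\tfrac12(j-0.33)_+^2\ge0 .
\]
This proves the first bound. For the second, use the tangent lines of the convex function $\Phi$ and the concave function $Y-Y_+^2$ at $1/4$:
\[
\Phi(\bar j)\ge\tfrac14(\tfrac12-\bar s_1)-\tfrac1{32},\qquad Y-Y_+^2\le\tfrac12Y+\tfrac1{16}.
\]
Then substitute $2Y+\bar s_1=2\ell-s_1+2-2\sqrt2$.
\end{proof}

\begin{definition}
A profile is \emph{competitive} if $Y\ge0.197$, $2\ell-s_1\ge1.585$ and $2\ell-\bar s_1\ge1.585$.
\end{definition}

\begin{corollary}\label{cor:competitive}
Theorem \ref{thm:profile} holds, with strict inequality, for profiles that are not competitive.
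\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:first} to the profile or its mirror. It gives $\F+(s_0+\bar s_0)/12<0.82241$, whereas $\alpha/2=0.82247\cdots$. Also $\phi(d)\le d/12$ on $[0,1]$.
\end{proof}

\chapter{Tail and Core}\label{ch:niche}

This chapter bounds the integral of $n$ over $[Z,\ell-\delta]$ from below, following Section \ref{ov:niche}. In this chapter and the next, the profile is competitive.
\begin{itemize}
\item Section \ref{sec:test} chooses the abscissa $X(t)$ at which the wall $b_t$ is used.
\item Section \ref{sec:tail} bounds the tail, to the right of $X(\pi/4)$.
\item Section \ref{sec:core} bounds the core, to the left of $X(\pi/4)$.
\end{itemize}

\section{Test Abscissas}\label{sec:test}

\begin{definition}
The \emph{deviations} of the profile from Romik's sofa are
\[
\lambda:=2(\ell-\ell^*),\qquad\psi:=s^*-s,\qquad\zeta:=\psi(\pi/4),\qquad e:=Y-Y^* .
\]
\end{definition}

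They satisfy
\begin{equation}\label{eq:dev}
a=a^*+\tfrac\lambda2\cos t+\psi\sin t,\quad 2e=\lambda+\zeta+\bar\zeta,\quad\ell-Z=\ell^*+e-\zeta,\quad\int_J\dot\psi\,dm=\zeta+s_0 .
\end{equation}
From $0\le s_1\le1$ and $Y\ge0.197$ we get
\[
-0.636\le\zeta\le0.365,\qquad e\ge-0.191,\qquad\kappa\ge0.611 .
\]

\begin{definition}
Put
\[
\theta:=\min(1,|\zeta|/\hat\sigma),\qquad\nu_1:=0.18+0.54(\zeta_--e_-),\qquad\nu:=\min\big(\zeta_-,\max(\hat\sigma,\nu_1)\big).
\]
The \emph{test abscissa} at $t\in J$ is
\[
X(t):=\ell-\delta-\nu-(1-\theta)\sigma(t).
\]
\end{definition}

The function $X$ is nondecreasing and at most $\ell-\delta$. For Romik's sofa it is $x_B$. The parameters $\theta$ and $\nu$ let it follow the wall $b_{\pi/4}$ while it stays in the middle piece.

\begin{lemma}\label{lem:valid}
We have $X(t)\ge\bx(t)\cdot u_0$ for $\pi/4\le t<\pi/2$. In particular, $X(\pi/4)\ge Z$.
\end{lemma}

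\begin{proof}
We first show that
\begin{equation}\label{eq:ends}
X(\pi/2)-Z\ge1-\kappa,\qquad X(\pi/4)-Z\ge0.07 .
\end{equation}
By \eqref{eq:dev}, $X(\pi/2)-Z=\delta+e-\zeta-\nu$. If $\zeta\le0$, this is at least $\delta+e\ge0.392$, and both claims follow. If $\zeta>0$, it equals $\kappa+s_1-\delta$. Since $2\kappa+s_1=2\ell-\bar s_1\ge1.585>1+\delta$, this number is at least $1-\kappa$ and at least $0.2$. That settles the case $\theta=1$. If $\theta<1$, then $X(\pi/4)-Z=\delta+e-\hat\sigma\ge0.07$.

Let $t\in J$. By \eqref{eq:concave} and concavity, $s(t)\ge s_1\cot t$ and $\bar s(\pi/2-t)\le\bar s_1\tan t$. Hence
\[
\bx(t)\cdot u_0-Z\le\Gamma(t):=\kappa\cos2t+\sin t-\cos t .
\]
For $t\le\pi/3$ we have
\[
\Gamma(t)=(\sin t-\cos t)\big(1-\kappa(\sin t+\cos t)\big)\le0.367\,(1-0.611\cdot1.366)<0.07\le X(t)-Z .
\]
For $t\ge\pi/3$, put $\rho:=\cos t\in[0,\frac12]$. Then
\[
\Gamma(t)\le1-\kappa-\rho+(2\kappa-\tfrac12)\rho^2,\qquad X(t)-Z\ge X(\pi/2)-Z-\tfrac12(1-\theta)\rho .
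\]
The first bound is convex in $\rho$ and the second is affine, so we compare them at the endpoints. At $\rho=0$, use \eqref{eq:ends}. At $\rho=\frac12$, the first is $\frac38-\frac\kappa2<0.07$, and the second is at least $X(\pi/4)-Z$ because $\hat\sigma>\frac14$.
\end{proof}

The next lemma says that $X(\pi/4)$ leaves enough room for the core.

\begin{definition}
On $I$, let $\hat a(t):=\ell\cos t+(1-s_1)\sin t-1$. By \eqref{eq:concave}, $a\le\hat a$.
\end{definition}

\begin{lemma}\label{lem:room}
At least one of the following holds.
\begin{enumerate}
\item $X(\pi/4)\ge x_B(\pi/4)+\lambda/2$.
\item $X(\pi/4)\ge\hat a\cos t-c\sin t+p^*\sin t$ for every $t\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) is equivalent to $\nu\le\theta\hat\sigma$. If it fails, then $\theta=1$ and $\hat\sigma<\nu\le\nu_1$. So $\zeta_--e_->0.248$, and
\[
\ell-Z\ge1.167+\zeta_--e_->\sqrt2 .
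\]
On $I$ we have $c\ge\ell\sin t+(1-\bar s_1)\cos t-1$ and $p^*=f-1$. Using $\ell\le\sqrt2$,
\begin{align*}
\ell-(\hat a\cos t-c\sin t+p^*\sin t)&\ge(\ell-Z)\sin2t-\ell(\sin2t-2\sin^2t)+\cos t-f\sin t\\
&\ge(\ell-Z-\sqrt2)\sin2t+\big(2\sqrt2\sin^2t+\cos t-f\sin t\big).
\end{align*}
By Lemma \ref{lem:data}(4), the last bracket is at least $1.027\sin^2t-0.658\sin t+1.007>0.9$. Also $\sin2t\ge\sin2\beta>0.54$. So the whole expression is at least
\[
0.54(\zeta_--e_-)+0.766\ge\delta+\nu_1\ge\ell-X(\pi/4).\qedhere
\]
\end{proof}

\section{The Tail}\label{sec:tail}

\begin{definition}
Put $\E:=\frac12\|\dot\psi+\theta\sigma\|^2-\frac12(\zeta+\nu)^2+\theta\nu M_1-\theta^2M_2$.
\end{definition}

\begin{theorem}\label{thm:tail}
We have
\[
\int_Z^{X(\pi/4)}b_{\pi/4}\,dx+\int_{X(\pi/4)}^{\ell-\delta}n\,dx\ge\frac{Y^2}2+T-y_B(\pi/4)\zeta+\int_J(1-r)\psi\sin t\,dt-\frac12\|\dot\psi\|^2+\E .
\]
\end{theorem}

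\begin{proof}
Let $\mu:=\theta\sigma-\nu$. Then $X=x_B+\lambda/2+\mu$ and $b_t(X(t))=y_B+\psi-\mu\cot t$. The first integral equals
\[
\tfrac12Y^2-\tfrac12\big(y_B(\pi/4)+\zeta-\mu(\pi/4)\big)^2 .
\]
By $n\ge0$ and Lemmas \ref{lem:under} and \ref{lem:valid}, the second is at least $\int_Jb_t(X(t))X'(t)\,dt$. Since $y_B'=-x_B'\cot t$, integration by parts turns this into
\[
\int_J(y_B+\psi)x_B'\,dt+\Big[(y_B+\psi)\mu-\tfrac12\mu^2\cot t\Big]_{\pi/4}^{\pi/2}+\int_J\big(\mu\dot\psi-\tfrac12\mu^2\big)\,dm .
\]
The bracket equals $\nu s_0$ at $\pi/2$, and the terms with $\mu(\pi/4)$ cancel between the two displays. By Lemma \ref{lem:data}(2), their sum is
\[
\frac{Y^2}2+T-y_B(\pi/4)\zeta+\int_J(1-r)\psi\sin t\,dt+\Big(\nu s_0-\frac{\zeta^2}2+\int_J\big(\mu\dot\psi-\tfrac12\mu^2\big)\,dm\Big).
\]
Substitute $s_0=\int_J\dot\psi\,dm-\zeta$ and $\mu=\theta\sigma-\nu$. The last parenthesis becomes $\E-\frac12\|\dot\psi\|^2$.
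\end{proof}

\section{The Core}\label{sec:core}

We first show that little of the core lies on the wrong side of $x=Z$.

\begin{lemma}\label{lem:north}
The points of $\bigcup_{t\in I}Q(t)$ with $x<Z$ and $y>b_{\pi/4}(x)$ form a set of area at most $e_-^2/50$.
\end{lemma}

\begin{proof}
Such a point is $\bz=(Z,Y)+\rho_1u_{\pi/4}+\rho_2v_{\pi/4}$ with $\rho_1,\rho_2>0$. Let $\bz_0:=(\bar s_1-\ell,1)$ and $\chi_0:=1-\sqrt2\kappa<0.14$. Then
\[
\bz_0-\bz=\chi u_{\pi/4}+(1-\rho_2)v_{\pi/4},\qquad\chi:=\chi_0-\rho_1 .
\]
By \eqref{eq:concave}, $c(t)\le\bz_0\cdot v_t-1$ on $I$. So if $\bz\in Q(t)$ with $t=\pi/4-\tau\in I$, then $\chi\sin\tau+(1-\rho_2)\cos\tau>1$. This forces $0<\chi<\chi_0$ and
\[
\rho_2<1-\sqrt{1-\chi^2}\le0.51\chi^2 .
\]
The area is therefore at most $0.17(\chi_0)_+^3$. Finally, $\chi_0\le\sqrt2(e_--0.094)\le0.72e_-$ because $e_-\le0.191$, and $0.17\cdot0.14\cdot0.72^2<1/50$.
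\end{proof}

\begin{definition}
The \emph{error term} of the core is $\displaystyle\Pi:=\frac1{78}\int_I(c'+\hat a-1)_+^2\,dt$.
\end{definition}

\begin{theorem}\label{thm:core}
We have
\[
\int_Z^{X(\pi/4)}(n-b_{\pi/4})\,dx\ge\int_I\big(p^*p-\tfrac12(p^*)^2\big)\,dt-\frac12\int_I\dot\psi^2dm-\Pi-\frac{e_-^2}{50}.
\]
The inequality is strict unless $\dot\psi=0$ almost everywhere on $I$.
\end{theorem}

\begin{proof}
\emph{Step 1: the envelope.} Define $\tilde a$ on $I$ so that $\tilde a/\sin t$ is the least concave majorant of $a/\sin t$ as a function of $m$. The difference $w:=\tilde a-a\ge0$ is Lipschitz and vanishes at both ends of $I$. On each component of $\{w>0\}$, the function $\tilde a/\sin t$ is affine in $m$. Since $\hat a/\sin t=\ell m+1-s_1-\sqrt{1+m^2}$ is concave, we have $\tilde a\le\hat a$.

Let $\tilde\bx,\tilde p,\tilde q,\tilde\xi$ belong to the pair $(\tilde a,c)$. Let $\tilde x$ be the $m$-derivative of $\tilde a/\sin t$. With $W:=w/\sin t$, put
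\[
D:=\tilde x-x_B-\lambda/2=\dot\psi+\dot W .
\]
The function $\tilde x$ is constant on each component of $\{w>0\}$, and $\dot W=0$ almost everywhere on $\{w=0\}$. So $\int_I\tilde x\dot W\,dm=0$, and hence $\int_ID\dot W\,dm=-\int_I(1-r)w\,dt$. Also $\int_I\dot W^2dm=\int_I(w'^2-w^2)\,dt$. Therefore
\begin{equation}\label{eq:energy}
\frac12\int_I\dot\psi^2dm=\frac12\int_ID^2dm+\int_I(1-r)w\,dt+\frac12\int_I(w'^2-w^2)\,dt .
\end{equation}

\emph{Step 2: the swept set.} Consider the interior points $t$ of $I$ at which $a$ and $\tilde a$ are differentiable. Let $U$ be the set of points
\[
\bz=\tilde\bx(t)-\rho v_t,\qquad0<\rho<\min(\tilde p(t),\hat\rho(t)),\qquad\hat\rho(t):=\frac{X(\pi/4)-\tilde\bx(t)\cdot u_0}{\sin t}.
\]
They lie to the left of $X(\pi/4)$. For such a point, $\tilde\xi/\sin t$ is a concave function of $m$. It vanishes at the given $t$, with $m$-derivative $(\tilde p-\rho)\sin t>0$. A concave function has at most one zero with positive derivative. So the parametrization of $U$ is injective. Concavity also gives $\xi(\pi/4)=\tilde\xi(\pi/4)<0$, so $U$ lies above the graph of $b_{\pi/4}$.

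By Lemma \ref{lem:sweep},
\[
|U|=\int_I\Omega(t)\,dt,\qquad\Omega:=\int_0^{\hat\rho_+}(\tilde p-\rho)_+\,d\rho .
\]
In case (1) of Lemma \ref{lem:room}, we have $(\tilde p-\hat\rho)\sin t=\tilde x-X(\pi/4)<D$, because $x_B$ is strictly increasing. We combine this with $\Omega\ge\frac12\tilde p_+^2-\frac12(\tilde p-\hat\rho)_+^2$. In case (2), we have $\hat\rho\ge p^*$, and so $\Omega\ge\int_0^{p^*}(\tilde p-\rho)\,d\rho$. In both cases
\[
\Omega\ge p^*\tilde p-\tfrac12(p^*)^2-\tfrac12D^2/\sin^2t,
\]
with strict inequality where $D\neq0$. Now $\tilde p=p-w'$ and $(p^*)'=r$, so
\begin{equation}\label{eq:swept}
|U|\ge\int_I\big(p^*p-\tfrac12(p^*)^2\big)\,dt+\int_Irw\,dt-\frac12\int_ID^2dm .
\end{equation}

\emph{Step 3: the wrongly counted points.} Let $U_0:=U\setminus\bigcup_{t\in I}Q(t)$. Take $\bz\in U_0$ with parameters $(t,\rho)$, so that $\eta(t)=\rho>0$. If $w(t)=0$, then $\xi(t)=0$ and $\xi'(t)=\tilde\xi'(t)<0$. Then $\bz$ would lie in the quadrant of a slightly smaller angle. So $t$ lies in a component $(t_1,t_2)$ of $\{w>0\}$.

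On this component $\tilde\xi/\sin t$ is affine in $m$, so $\tilde\xi>0$ on $[t_1,t)$. In particular $\xi(t_1)>0$, and hence $\eta(t_1)\le0$. Let $\tau$ be the last zero of $\eta$ in $[t_1,t)$. Then $\eta>0$ just after $\tau$, so $\xi(\tau)\le0<\tilde\xi(\tau)$. This means that
\[
\bz=\bx(\tau)+\rho_1u_\tau,\qquad0\le\rho_1<w(\tau).
\]
If $c$ is differentiable at $\tau$, then also $q(\tau)+\rho_1=\eta'(\tau)\ge0$. The other values of $\tau$ give countably many segments. By Lemma \ref{lem:sweep} and $q+w=\tilde q\le c'+\hat a$,
\begin{equation}\label{eq:lost}
|U_0|\le\int_I\int_0^w(q+\rho_1)_+\,d\rho_1\,dt\le\int_Iw\,dt+\int_Iw\,(c'+\hat a-1)_+\,dt .
\end{equation}

\emph{Step 4: conclusion.} By Lemmas \ref{lem:under} and \ref{lem:north}, the left side of the theorem is at least $|U|-|U_0|-e_-^2/50$. Combine \eqref{eq:energy}, \eqref{eq:swept} and \eqref{eq:lost}. The integrals of $(1-r)w$, $rw$ and $-w$ cancel. It remains to show that
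\[
\frac12\int_I(w'^2-w^2)\,dt-\int_Iw\,(c'+\hat a-1)_+\,dt\ge-\Pi .
\]
Since $(\pi/(\pi/4-\beta))^2>40.1$, Wirtinger's inequality gives $\int_Iw'^2dt\ge40.1\int_Iw^2dt$. The claim now follows from $wx\le\frac{39}2w^2+\frac1{78}x^2$, and it is strict unless $w=0$. So equality in the theorem requires $w=0$ and $D=0$ almost everywhere, and then $\dot\psi=0$ almost everywhere on $I$.
\end{proof}

\chapter{The Profile Inequality}\label{ch:ineq}

Section \ref{sec:quadratic} shows that $\E$ controls the error term. Section \ref{sec:sum} adds the estimates and proves Theorem \ref{thm:profile}.

\section{Quadratic Terms}\label{sec:quadratic}

\begin{definition}
Let $E_0:=\zeta+\theta M_1$ if $\zeta>0$, and $E_0:=0$ otherwise. On $J$, put $E:=\dot\psi+\theta\sigma-E_0$.
\end{definition}

\begin{lemma}\label{lem:error}
We have $\Pi+\bar\Pi\le\frac12e_+^2+\frac1{40}(\zeta_-^2+\bar\zeta_-^2)+\frac1{10}(\|E\|^2+\|\bar E\|^2)$.
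\end{lemma}

\begin{proof}
Let $t\in I$ and $\tau:=\pi/2-t\in[\pi/4,\gamma]$. Differentiating $c$ and using $\bar s(\tau)\le\bar s_1$ gives
\[
c'+\hat a-1\le2\ell\cos t+(\zeta-\bar\zeta)\sin t-\bar\varrho(\tau)\sec t-2 .
\]
Here $2\ell=4\delta+2e-\zeta-\bar\zeta$. We have $\varrho^*(\tau)=\delta+\sigma(\tau)-\sin t$, $\sigma(\tau)>0.142$ and $M_1-\sigma(\tau)<0.054$. Hence
\[
\bar\varrho(\tau)=\varrho^*(\tau)-\bar E(\tau)+\bar\theta\sigma(\tau)-\bar E_0\ge0.67-\sin t-\bar E(\tau)-\bar\zeta_+ .
\]
After substitution, the terms that contain no deviation add up to
\[
\sec t\,(4\delta\cos^2t-2\cos t+\sin t-0.67)\le\sec t\,(-0.349+\sin t-1.133\sin^2t)<0,
\]
by Lemma \ref{lem:data}(4). Since $\sec t\le\cos t+\sin t$ on $I$, we obtain
\[
(c'+\hat a-1)_+\le2e_+\cos t+\zeta_-(\cos t-\sin t)+\bar\zeta_-(\cos t+\sin t)+|\bar E(\tau)|\sec t .
\]
In $L^2(I,dt)$, the norms of $2\cos t$, $\cos t-\sin t$ and $\cos t+\sin t$ are less than $1.21$, $0.28$ and $0.96$. The last term has norm at most $\|\bar E\|$. Thus
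\[
\sqrt{78\,\Pi}\le1.21e_++0.28\zeta_-+0.96\bar\zeta_-+\|\bar E\| .
\]
With the mirror estimate and the triangle inequality in $\R^2$, this gives
\[
\sqrt{78(\Pi+\bar\Pi)}\le1.21\sqrt2\,e_++1.24\,(\zeta_-^2+\bar\zeta_-^2)^{1/2}+(\|E\|^2+\|\bar E\|^2)^{1/2}.
\]
The Cauchy--Schwarz inequality finishes the proof, since $4\cdot1.21^2+40\cdot1.24^2+10<78$.
\end{proof}

\begin{lemma}\label{lem:gain}
The quantity
\[
\mathcal G:=\E-\tfrac1{10}\|E\|^2-\tfrac1{40}\zeta_-^2+0.48e_-^2
\]
satisfies $\mathcal G\ge\phi(s_0)$. If $\mathcal G=0$, then $\zeta=0$, $e\ge0$, and $\dot\psi=0$ almost everywhere on $J$.
\end{lemma}

\begin{proof}
\emph{Case 1: $\zeta\ge-\hat\sigma$.} If $\zeta>0$, then $\nu=0$ and $\int_JE\,dm=s_0\ge0$. So $\|\dot\psi+\theta\sigma\|^2\ge\|E\|^2+E_0^2$. If $\zeta\le0$, then $\nu=|\zeta|=\theta\hat\sigma$ and $\int_JE\,dm=s_0-(1-M_1/\hat\sigma)|\zeta|$. In both situations,
\[
\E\ge\tfrac12\|E\|^2+\theta|\zeta|M_1-\theta^2M_2,\qquad s_0\le\|E\|+0.38|\zeta| .
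\]
Since $|\zeta|/0.365\le\theta\le|\zeta|/\hat\sigma$ and $M_1-M_2/\hat\sigma>0.042$, we get $\E\ge\frac12\|E\|^2+\frac19\zeta^2$. Also $\phi(s_0)\le\frac16\|E\|^2+\frac1{40}\zeta^2$. Hence
\[
\mathcal G\ge\phi(s_0)+\tfrac15\|E\|^2+\tfrac1{20}\zeta^2+0.48e_-^2,
\]
and both claims follow.

\emph{Case 2: $j:=-\zeta\in(\hat\sigma,0.636]$.} We show that $\mathcal G>1/100$. Here $\theta=1$, so
\[
\mathcal G\ge G(j,\nu)+0.48e_-^2,\qquad G(j,\nu):=-\tfrac12(j-\nu)^2+0.1956\,\nu-0.048-\tfrac1{40}j^2 .
\]
The function $G$ increases in $\nu$ for $\nu\le j$, and $\min(j,\nu_1)\le\nu\le j$. So it is enough to treat $\nu=j$ and $\nu=\nu_1$. First, $G(j,j)\ge G(0.314,0.314)>0.0109$. Second, for fixed $e_-$, the function
\[
G\big(j,\,0.18+0.54(j-e_-)\big)+0.48e_-^2
\]
is concave in $j$. At $j=0.314$ and $j=0.636$ it is at least
\[
0.017-0.087e_-+0.334e_-^2>0.011\qquad\text{and}\qquad0.037-0.167e_-+0.334e_-^2>0.016
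\]
respectively.
\end{proof}

\section{Adding the Estimates}\label{sec:sum}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
By Corollary \ref{cor:competitive}, we may assume that the profile is competitive. By Lemma \ref{lem:valid} and its mirror version, $|Z|\le\ell-\delta$. So
\[
\F=\ell-\mathcal R-\bar{\mathcal R},\qquad\mathcal R:=\int_{\ell-\delta}^\ell(1-k)\,dx+\int_Z^{\ell-\delta}n\,dx .
\]
We have $\varrho=\varrho^*-\dot\psi$, and integration by parts gives $\int\varrho^*\dot\psi\,dm=\delta s_0+\int r\psi\sin t\,dt$. So Lemma \ref{lem:end} reads
\begin{equation}\label{eq:endlin}
\int_{\ell-\delta}^\ell(1-k)\,dx\ge\frac12\int(\varrho^*)^2dm-\int r\psi\sin t\,dt+\frac12\int\dot\psi^2dm .
\end{equation}
By \eqref{eq:dev}, $p-p^*=\lambda\sin t+\bar\psi(\pi/2-t)\cos t-(\psi\sin t)'$. With \eqref{eq:balance}, this gives
\begin{equation}\label{eq:corelin}
\int_Ip^*(p-p^*)\,dt=\lambda\int_Ip^*\sin t\,dt+\int_J(2r-1)\bar\psi\sin t\,dt+\int_Ir\psi\sin t\,dt-\frac{p^*(\pi/4)}{\sqrt2}\zeta .
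\end{equation}
Add \eqref{eq:endlin} and Theorems \ref{thm:tail} and \ref{thm:core}. Use \eqref{eq:corelin} and Lemma \ref{lem:data}(1), and discard the integral of $\frac12\dot\psi^2$ over $0<t<\beta$. The result is
\begin{equation}\label{eq:half}
\begin{split}
\mathcal R\ge{}&\frac12\int(\varrho^*)^2dm+T+\frac12\int_I(p^*)^2dt+\frac{Y^2}2-Y^*\zeta+\lambda\int_Ip^*\sin t\,dt\\
&+\int_J(2r-1)(\bar\psi-\psi)\sin t\,dt+\E-\Pi-\frac{e_-^2}{50}.
\end{split}
\end{equation}
This is strict unless $\dot\psi=0$ almost everywhere on $(0,\pi/4)$.

Now add the mirror inequality. The integrals containing $\bar\psi-\psi$ cancel. By \eqref{eq:dev},
\[
Y^2-Y^*(\zeta+\bar\zeta)=(Y^*)^2+\lambda Y^*+e^2 .
\]
By Lemma \ref{lem:data}(1), the multiples of $\lambda$ add up to $\lambda/2=\ell-\ell^*$. Lemma \ref{lem:value} evaluates the constant terms. With Lemmas \ref{lem:error} and \ref{lem:gain}, we get
\[
\frac\alpha2-\F\ge e^2-\frac{e_-^2}{25}+\E+\bar\E-\Pi-\bar\Pi\ge\frac{e_+^2}2+\mathcal G+\bar{\mathcal G}\ge\phi(s_0)+\phi(\bar s_0).
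\]

Suppose that $\F=\alpha/2$. Then $e=\zeta=\bar\zeta=0$, so $\lambda=0$. The derivative $\dot\psi$ vanishes almost everywhere on $J$ by Lemma \ref{lem:gain}, and on $(0,\pi/4)$ by equality in \eqref{eq:half}. So $\psi=0$, and likewise $\bar\psi=0$.
\end{proof}

\chapter{Optimality of Romik's Sofa}\label{ch:main}

This chapter proves Theorem \ref{thm:main}. Section \ref{sec:angles} finds the hallways that a large sofa must fit. Section \ref{sec:round} builds two profiles from it, as in Section \ref{ov:angle}. Section \ref{sec:final} applies the profile inequality. Throughout, $S$ is an ambidextrous sofa with $|S|\ge\alpha$.

\section{Hallway Angles}\label{sec:angles}

\begin{definition}
An angle $t$, taken modulo $\pi$, is \emph{narrow} if $S$ has width at most one in the direction $u_t$. The set $S$ \emph{fits at} $t$ if it lies in a translate of $R_tL$.
\end{definition}

If $S$ fits at $t$, then \eqref{eq:forbidden} has no solution with $\bz,\bz_1,\bz_2\in S$.

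\begin{lemma}\label{lem:angles}
After a rotation of $S$, there is an angle $\omega\in(\pi/4,\pi/2]$ with $\cot\omega<0.766$ and the following properties.
\begin{enumerate}
\item The angles $\omega$ and $\pi/2$ are narrow.
\item $S$ fits at $t$ and at $t+\pi$ for every $t\in[0,\omega]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two unit strips that cross at an angle $\epsilon\le\pi/2$ meet in area $1/\sin\epsilon$. So the angle between any two narrow directions satisfies $\tan\epsilon\le(\alpha^2-1)^{-1/2}<0.766$, and is less than $\pi/4$. The narrow angles form a nonempty closed set. They therefore lie in an interval of such a length $\epsilon$ with narrow endpoints. Rotate $S$ so that this interval is $[\omega,\pi/2]$, with $\omega=\pi/2-\epsilon$.

Every horizontal line meets $R_{-\pi/4}L$ and $R_{3\pi/4}L$ in segments of length $\sqrt2<\alpha$. So $S$ does not fit at any angle congruent to $-\pi/4$ modulo $\pi$.

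View each of the two motions from $S$, and follow the angle $t$ of the hallway continuously. The hallway $L'$ is a translate of $R_{-\pi/2}L$. So the starting angles are $t_0$ and $t_0-\pi/2$, where $t_0+\pi/2$ is narrow. After a further half-turn if necessary, $t_0\in[-\epsilon,0]$. By the previous paragraph, $t$ stays in $(-\pi/4,3\pi/4)$ during the first motion, and in $(-5\pi/4,-\pi/4)$ during the second.

At one end of each motion $t+\pi/2$ is narrow, and at the other end $t$ is narrow. So the first motion joins $[-\epsilon,0]$ to $[\omega,\pi/2]$, and the second joins the translates of these intervals by $-\pi$. The intermediate value theorem gives (2).
\end{proof}

Translate $S$ so that $S\subset H$ and its projection to the $x$-axis is $[-\ell,\ell]$.

\begin{lemma}\label{lem:length}
We have $\delta<\ell\le\sqrt2$.
\end{lemma}

\begin{proof}
First, $2\ell\ge|S|>2\delta$. Next, suppose that $\bz_1,\bz_2\in S$ satisfy $\bz_1-\bz_2=\rho u_\tau$ with $\rho>2\sqrt2$ and $|\tau|\le\pi/2$. As $\pi/2$ and $\omega$ are narrow, we have $|\tau|<\pi/4$ and $\omega-\tau>\pi/4$. So $t:=\tau+\pi/4$ lies in $(0,\omega)$.

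Since $S$ is connected, it contains a point $\bz=\frac12(\bz_1+\bz_2)+hv_\tau$ of the perpendicular bisector. If $h\le0$, then \eqref{eq:forbidden} holds at $t$. If $h\ge0$, it holds at $t+\pi$ with $\bz_1$ and $\bz_2$ exchanged. Both contradict Lemma \ref{lem:angles}. So $S$ has diameter at most $2\sqrt2$.
\end{proof}

\section{Rounding the Rhombus}\label{sec:round}

From now on, $m:=\cot\omega$ and $\epsilon:=\pi/2-\omega$.

\begin{definition}
If $m=0$, let $P=P':=H$. Otherwise, let $P$ be the rhombus cut from $H$ by a unit strip with normal $u_\omega$ that contains $S$. Let $\mathbf o$ be its center, and put
\[
P':=\{\bz:\ |(\bz-\mathbf o)\cdot u_t|\le\tfrac12\ \text{ for all }t\in[\omega,\pi/2]\}.
\]
\end{definition}

For $m>0$, the set $P'$ is $P$ with its two obtuse corners replaced by arcs of the inscribed circle. It has the same projection to the $x$-axis as $P$, and
\[
|P\setminus P'|=\tfrac12\big(\tan\tfrac\epsilon2-\tfrac\epsilon2\big)\le\tfrac16\tan^3\tfrac\epsilon2\le m^3/48<1/100 .
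\]

\begin{definition}
For $|x|\le\ell$, consider the sections of $S$ and $P'$ on the vertical line at $x$. Let $k(x)$ be the smaller of their maxima, and $n(x)$ the larger of their minima. Put $k^\circ(x):=1-n(-x)$ and $n^\circ(x):=1-k(-x)$. The superscript $\circ$ marks quantities computed from $(k^\circ,n^\circ)$.
\end{definition}

\begin{lemma}\label{lem:split}
Both $(k,n)$ and $(k^\circ,n^\circ)$ are profiles, and
\[
|S|\le\F+\F^\circ+m^3/48,\qquad s(\omega)+s^\circ(\omega)\ge2\ell m-m^2/2 .
\]
\end{lemma}

\begin{proof}
The functions are semicontinuous, hence Borel, and $\ell$ is admissible by Lemma \ref{lem:length}. For $0<t<\pi/2$, the inequalities \eqref{eq:forbidden} persist when $\bz_1,\bz_2$ move up and $\bz$ moves down. So a violation for $(k,n)$ gives one with three points of $S$, and also one with three points of $P'$. The former is impossible for $t\le\omega$, and the latter for $t\ge\omega$. The pair $(k^\circ,n^\circ)$ arises in the same way from the image of $S$ under $(x,y)\mapsto(-x,1-y)$. That image also fits at every $t\in[0,\omega]$.

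By the definition of the value,
\[
\F+\F^\circ=\int_{-\ell}^\ell(k-n)\,dx\ge|S|-|P\setminus P'| .
\]
Finally, $(\bz_1-\bz)\cdot u_\omega\le1$ for $\bz_1$ on the graph of $k$ and $\bz$ on the graph of $n$. Take the supremum with $\bz_1$ in the right end piece and $\bz$ in the left end piece. This gives
\[
2\ell\cos\omega+\big(1-s(\omega)-s^\circ(\omega)\big)\sin\omega\le1 .
\]
Divide by $\sin\omega$ and use $\sqrt{1+m^2}\le1+m^2/2$.
\end{proof}

\section{Optimality and Uniqueness}\label{sec:final}

\begin{theorem}\label{thm:angle}
We have $\omega=\pi/2$.
\end{theorem}

\begin{proof}
Suppose that $m>0$. Let $d:=(s_0+s_0^\circ)/2$ and $h:=(s(\omega)+s^\circ(\omega))/2$. By Theorem \ref{thm:profile} and Lemma \ref{lem:split}, $\phi(s_0)+\phi(s_0^\circ)\le m^3/48<1/100$. Hence
\begin{equation}\label{eq:small}
d^2\le m^3/8 .
\end{equation}
Apply the second bound of Lemma \ref{lem:first} to both profiles, and use \eqref{eq:concave}. This gives
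\[
\alpha-\tfrac1{100}\le\sqrt2-\tfrac9{16}+\tfrac12(2\ell-h),\qquad\text{so}\qquad2\ell\ge1.56+h .
\]
Then Lemma \ref{lem:split} gives $(2-m)h\ge m(1.56-m/2)$. Also $h\le d+\delta m$, because $\varrho,\varrho^\circ\le\delta$. Using $1/(2-m)\ge\frac49(1+m)$, we find
\[
\frac dm\ge\frac12+\frac{0.56}{2-m}-\delta\ge0.16+0.24m .
\]
So $d^2\ge4\cdot0.16\cdot0.24\,m^3>m^3/8$. This contradicts \eqref{eq:small}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $S$ be an ambidextrous sofa with $|S|\ge\alpha$, placed as above. By Theorem \ref{thm:angle}, $m=0$. So $k$ and $n$ are the top and the bottom of $S$, and
\[
|S|\le\F+\F^\circ\le\alpha .
\]
This proves the bound. With Proposition \ref{pro:romik}, it also gives $|\Sigma|=\alpha$.

We now have $\F=\F^\circ=\alpha/2$. By Theorem \ref{thm:profile}, $\ell=\ell^*$ and all four depth functions equal $s^*$. So the two end pieces of $S$ lie in $K$. The middle piece lies in $[-\delta,\delta]\times[0,1]\subset K$. By Lemma \ref{lem:under}, $S$ is disjoint from $N$ and $N'$. Thus $S\subseteq\Sigma$. The interior points of $\Sigma$ outside $S$ form an open set of area zero, so there are none. Since $\Sigma$ is the closure of its interior, $S=\Sigma$.
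\end{proof}

\begin{corollary}\label{cor:zigzag}
Consider a corridor of unit width with one right-angled turn to each side, joined by a straight middle part. Let $S$ be a compact connected set whose diameter is less than the distance between the two outer arms. If $S$ can move from one outer arm to the other, then $|S|\le\alpha$, with equality only if $S$ is congruent to $\Sigma$.
\end{corollary}

\begin{proof}
Assume that $|S|\ge\alpha$. The motions were used only in Lemma \ref{lem:angles}, so it is enough to prove that lemma for $S$. Prolonging the middle part in either direction gives two hallways, whose angles differ by $\pi$. The set $S$ never meets both outer arms, so it always lies in one of these hallways. Hence their angles, seen from $S$, are never congruent to $-\pi/4$ modulo $\pi$. One stays in $(-\pi/4,3\pi/4)$ and the other in $(-5\pi/4,-\pi/4)$, modulo $2\pi$.

At some time before $S$ first meets the last arm, it lies in the middle part. The same is true at some time after it last meets the first arm. So in each of the two hallways $S$ moves from one arm to the other, and the proof of Lemma \ref{lem:angles} ends as before.
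\end{proof}

\appendix
\chapter{Table of Symbols}

\begin{center}
\begin{tabular}{lll}
\toprule
Symbol&Meaning&Section\\
\midrule
$I,J$&The intervals $[\beta,\pi/4]$ and $[\pi/4,\pi/2]$&\ref{sec:walls}\\
$m$, $dm$, $\|\cdot\|$&$\cot t$, $dt/\sin^2t$, the norm of $L^2(J,dm)$&\ref{sec:walls}\\
$\bx,Q,p,q$&Inner corner and quadrant; $\bx'=-pu_t+qv_t$&\ref{sec:walls}\\
$\bA,\bB,r$&Outer and inner envelopes of $\Sigma$; $\bA'=rv_t$&\ref{sec:data}\\
$\delta$&Length of an end piece&\ref{sec:data}\\
$\sigma,\hat\sigma,M_1,M_2,T$&Data of the tail of $\Sigma$&\ref{sec:data}\\
$k,n,\ell,\F$&A profile, its half-length and its value&\ref{sec:statement}\\
$s,\varrho,s_0,s_1$&Depth function, its derivative, its values at $m=0,1$&\ref{sec:statement}\\
$a,c,b_t$&Inner walls of a profile&\ref{sec:first}\\
$(Z,Y),\kappa$&Inner corner at $\pi/4$; $\kappa=Y+\sqrt2-1$&\ref{sec:first}\\
$\lambda,\psi,\zeta,e$&Deviations from $\Sigma$&\ref{sec:test}\\
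$X,\theta,\nu$&Test abscissa and its parameters&\ref{sec:test}\\
$\E,\Pi$&Quadratic term of the tail, error term of the core&\ref{sec:tail}, \ref{sec:core}\\
$\omega$&Angle up to which the sofa is known to fit&\ref{sec:angles}\\
\bottomrule
\end{tabular}
\end{center}

\backmatter
\end{document}
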